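\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\PMod}{\mathsf{PMod}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{extTheorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\newtheorem*{remark}{Remark}

\title[Nonsolvable Subgroups have Nonsolvable Representations]{Nonsolvable Subgroups of Mapping Class Groups have Nonsolvable Representations}
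\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a subgroup of the mapping class group of a surface of finite type, and suppose that $H$ is not virtually abelian. Lubotzky asked whether the mapping class group has a linear representation in which the image of $H$ is not virtually solvable. Hadari proved this for surfaces with boundary. We prove it for closed surfaces as well, by applying $p$-adic flows to integral quantum representations. The main step is that a non-abelian subgroup of the Torelli group has a free subgroup of rank two in its $\mathsf{SO}(3)$ quantum image at every large prime level. As an application we prove Ivanov's conjecture that, in a subgroup of a mapping class group, the maximal subgroups of finite index have nilpotent intersection.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface of negative Euler characteristic, obtained from a closed surface by removing finitely many points, possibly none. Let $\Mod(S)$ be its mapping class group, and let $\Mod^\pm(S)$ be the extension that also allows orientation-reversing classes.

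Subgroups of $\Mod^\pm(S)$ resemble linear groups in many ways. For instance, each of them is virtually abelian or contains a non-abelian free group \cite{BLM83,Ivanov92}. Properties of their \emph{finite quotients} are harder to obtain, because for linear groups these come from reducing matrices modulo primes. This leads to a question of Lubotzky, recorded in \cite{Hadari20}: if a subgroup is not virtually solvable, does some linear representation of the mapping class group keep it so? A. Hadari gave the following answer, using the homology of finite covers.

\begin{extTheorem}[Hadari \cite{Hadari20}]
Suppose a compact orientable surface has nonempty boundary. Then each subgroup of its mapping class group that is not virtually solvable has a non-virtually-solvable image in some homological representation.
\end{extTheorem}

To our knowledge, the case of closed surfaces has remained open. We answer the question for every $S$, by a method that does not use Hadari's theorem.

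\begin{theorem}
\label{thm:main}
Let $H\leq\Mod^\pm(S)$ be a subgroup that is not virtually abelian. Then there is a representation $\psi\colon\Mod^\pm(S)\to\GL_d(\C)$ such that $\psi(H)$ contains a non-abelian free group.
\end{theorem}

For a closed surface $\Sigma$, the representation is explicit. It is built from the action on $H_1(\Sigma;\Z)$ and from the $\mathsf{SO}(3)$ Witten--Reshetikhin--Turaev representation $\rho_p$, for any large prime $p$. Subgroups that homology does not see are handled by the next result.

\begin{theorem}
\label{thm:quantum}
Let $\Sigma$ be closed of genus at least $2$, and let $H$ be a non-abelian subgroup of its Torelli group. Then $\rho_p(H)$ contains a non-abelian free group for all but finitely many primes $p$.
\end{theorem}

Results of this kind were known for particular subgroups. Funar and Kohno found free subgroups in the quantum images of the Johnson subgroups \cite{FK14}, and Koberda and Santharoubane found infinite images for point-pushing subgroups \cite{KS16}.

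Our application concerns the group $\Phi_f(G)$, the intersection of the maximal subgroups of finite index in a group $G$. Platonov proved that $\Phi_f(G)$ is nilpotent when $G$ is finitely generated and linear (see \cite{Wehrfritz73}). Ivanov proved that the ordinary Frattini subgroup of a finitely generated subgroup of $\Mod(S)$ is nilpotent, and conjectured the same for $\Phi_f$ \cite{Ivanov92,Ivanov06}. Masbaum and Reid used quantum representations to verify this for closed mapping class groups and their normal subgroups \cite{MR16}. We prove the conjecture, without assuming finite generation.

\begin{theorem}
\label{thm:frattini}
Let $N\leq\Mod^\pm(S)$ be a subgroup.
\begin{enumerate}[(a)]
\item If $N$ has solvable image in every finite quotient of $\Mod^\pm(S)$, then $N$ is virtually abelian.
\item If $N$ has nilpotent image in every finite quotient of $\Mod^\pm(S)$, then $N$ is nilpotent.
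\end{enumerate}
In particular, $\Phi_f(G)$ is nilpotent for every subgroup $G\leq\Mod^\pm(S)$.
\end{theorem}

\subsection{Proof Sketch}
Quantum representations are asymptotically faithful, so two classes that do not commute still do not commute at large level. This alone does not exclude a virtually abelian image, since the index of the abelian subgroup could grow with $p$. We remove the word ``virtually'' by viewing the same matrices at two places of the cyclotomic field. Let $\cK$ be the Johnson kernel.
\begin{enumerate}
\item At a place above $p$, each element of $[\cK,\cK]$ is the time-one map of a $p$-adic flow. Hence every subgroup of $[\cK,\cK]$ has connected Zariski closure. If its image is virtually solvable, then its commutators are unipotent.
\item At a suitable complex place the representation is unitary, so a unipotent element is trivial.
\end{enumerate}
The subgroup $[\cK,\cK]$ does not depend on $p$, so we may fix a nontrivial commutator first and choose the level afterwards.

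The integrality behind (1) is due to Gilmer and Masbaum \cite{GM07,GM14}. The resulting congruence filtration was compared with the Johnson filtration by Detcherry and Santharoubane \cite{DS}. The idea of placing $[\cK,\cK]$ in a torsion-free congruence subgroup appears, to our knowledge, in Detcherry's work \cite{Detcherry} on the Andersen--Masbaum--Ueno conjecture, where it produces single elements of infinite order. We do not use any result of these last two papers.

\subsection{Outline of the Paper}
Section \ref{sec:flows} treats flows of $p$-adic matrices, and section \ref{sec:input} lists the published results that we need. Section \ref{sec:local} combines them to prove Theorem \ref{thm:quantum}. Theorem \ref{thm:main} is proved in section \ref{sec:representations} and Theorem \ref{thm:frattini} in section \ref{sec:finite}. Section \ref{sec:generalization} describes the limits of the method.

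\subsection{Standing Notations}
The letter $p$ denotes a prime with $p\geq 5$, and $\Sigma$ denotes a closed surface of genus $g\geq 2$. We write
\[\sigma\colon\Mod(\Sigma)\to\Sp_{2g}(\Z)\]
for the action on homology, $\cI=\ker\sigma$ for the Torelli group, and $\cK\leq\cI$ for the subgroup generated by Dehn twists along separating curves. The derived subgroup of a group $G$ is $G'$.

\section{Flows of Matrices and Connected Closures}
\label{sec:flows}

The arguments of this section are classical. They are the linear case of the interpolation of iterates in \cite{Poonen14}, used as in the Skolem--Mahler--Lech theorem.

\subsection{Definitions and Notations}

Let $E$ be a finite extension of $\Q_p$, with ring of integers $\mathcal{O}_E$ and valuation normalized by $\val(p)=1$. The valuation of a matrix is the least valuation of its entries. Put
\[U_d(E)=\left\{a\in\GL_d(\mathcal{O}_E) : \val(a-1)>\frac1{p-1}\right\},\]
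which is a subgroup of $\GL_d(\mathcal{O}_E)$.

We write $E\langle t\rangle$ for the ring of power series whose coefficients tend to $0$. By Strassmann's theorem, a nonzero element of $E\langle t\rangle$ has finitely many zeros in $\Z_p$.

\subsection{The flow of a matrix}

\begin{lemma}
\label{lem:flow}
For $a\in U_d(E)$, there is a matrix $a^t$ with entries in $E\langle t\rangle$ whose value at each integer $n\geq 0$ is $a^n$.
\end{lemma}
\begin{proof}
Define
\[a^t=\sum_{k=0}^\infty t(t-1)\cdots(t-k+1)\,\frac{(a-1)^k}{k!}.\]
Since $\val(k!)\leq k/(p-1)$, all coefficients of the $k$-th summand have valuation at least
\[k\left(\val(a-1)-\frac1{p-1}\right).\]
This tends to infinity, so the sum converges in $E\langle t\rangle$. At $t=n$ it is the binomial expansion of $a^n$.
\end{proof}

\subsection{Connectedness}

Zariski closures are taken in $\GL_d$ over an algebraic closure $\overline{E}$.

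\begin{proposition}
\label{prop:connected}
Every subgroup $L\leq U_d(E)$ has connected Zariski closure.
\end{proposition}
\begin{proof}
Let $\mathbf{G}$ be the closure of $L$, let $\mathbf{G}^\circ$ be its identity component, and put $m=[\mathbf{G}:\mathbf{G}^\circ]$. Fix $a\in L$. Let $P$ be any polynomial in the matrix entries that vanishes on $\mathbf{G}^\circ$. Its coefficients lie in a finite extension $E_1$ of $E$, so $P(a^t)\in E_1\langle t\rangle$ by Lemma \ref{lem:flow}.

We have $a^{mn}\in\mathbf{G}^\circ$ for every $n\geq 0$. Thus $P(a^t)$ has infinitely many zeros in $\Z_p$ and vanishes identically. Setting $t=1$ gives $P(a)=0$. As $P$ was arbitrary, $a\in\mathbf{G}^\circ$. Hence $L\subset\mathbf{G}^\circ$, and $\mathbf{G}=\mathbf{G}^\circ$.
\end{proof}

\begin{corollary}
\label{cor:unipotent}
If $L\leq U_d(E)$ is virtually solvable, then every element of $L'$ is unipotent.
\end{corollary}
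\begin{proof}
Let $L_0\leq L$ be solvable of finite index. Its closure is a solvable closed subgroup of finite index in the closure $\mathbf{G}$ of $L$. Since $\mathbf{G}$ is connected, the two closures agree. By the Lie--Kolchin theorem, $\mathbf{G}$ is conjugate to a group of upper triangular matrices.
\end{proof}

\section{Input from Surface Topology}
\label{sec:input}

\subsection{Subgroups of Mapping Class Groups}

We use the following facts, together with the finite generation of $\Mod^\pm(S)$.
\begin{itemize}
\item[\textbf{(M1)}] A virtually solvable subgroup of $\Mod^\pm(S)$ is virtually abelian \cite{BLM83}.
\item[\textbf{(M2)}] A subgroup of $\cI$ is abelian or contains a non-abelian free group \cite[Ch.~8]{Ivanov92}.
\item[\textbf{(M3)}] The quotient $\cI/\cK$ is abelian. This is due to Johnson \cite{Johnson85} for $g\geq 3$. For $g=2$ one has $\cI=\cK$ \cite{Powell78}.
\item[\textbf{(M4)}] For each prime $\ell$, the kernel of the action of $\Mod(S)$ on $H_1(S;\F_\ell)$ is residually a finite $\ell$-group \cite{Paris09}.
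\end{itemize}

\subsection{Integral Quantum Representations}

Put $R_p=\Z[\zeta_{4p}]$ and $h=1-\zeta_p\in R_p$, where $\zeta_n$ is a primitive $n$-th root of unity. The $\mathsf{SO}(3)$ theory of \cite{BHMV95} gives a projective representation of $\Mod(\Sigma)$ on a vector space $V_p(\Sigma)$. Gilmer and Masbaum \cite{GM07} constructed an invariant free lattice in it. After extending scalars to $R_p$, we obtain a free $R_p$-module $\cS_p$ of finite rank and a homomorphism
\[\rho_p\colon\Mod(\Sigma)\to\PGL(\cS_p)=\GL(\cS_p)/R_p^\times.\]
It has the following properties.
\begin{itemize}
\item[\textbf{(Q1)}] \emph{Unitarity.} For a suitable embedding $R_p\hookrightarrow\C$, the image of $\rho_p$ lies in the projective unitary group of a positive definite Hermitian form \cite{BHMV95,MR12}.
\item[\textbf{(Q2)}] \emph{Separating twists.} If $\tau$ is the Dehn twist along a separating curve, then in some $R_p$-basis of $\cS_p$, the class $\rho_p(\tau)$ is represented by a diagonal matrix whose diagonal entries are powers of $\zeta_p$ \cite{GM07,GM14}.
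\item[\textbf{(Q3)}] \emph{Asymptotic faithfulness.} If $f\in\cK$ and $f\neq 1$, then $\rho_p(f)\neq 1$ for all sufficiently large primes $p$ \cite{FWW02,Andersen06}.
\end{itemize}

\begin{remark}
We indicate how to read (Q2) and (Q3) from the sources.

For (Q2), Gilmer and Masbaum attach a basis of $\cS_p$ to a lollipop tree in a handlebody bounded by $\Sigma$. Each basis vector has a definite even color on every stick edge and trunk edge of the tree. It is therefore an eigenvector for the twist along the meridian of such an edge, and the eigenvalue is a $p$-th root of unity. Every essential separating curve is such a meridian for some choice of handlebody and tree.

For (Q3), Freedman, Walker and Wang show that a non-central mapping class is non-scalar on the $\mathsf{SU}(2)$ space $V_{2r}(\Sigma)$ for all large $r$. Nontrivial elements of $\cK$ are non-central. For odd $p$ there is an equivariant decomposition $V_{2p}\cong V_2'\otimes V_p$ \cite[Thm.~1.5]{BHMV95}. Separating twists act by scalars on $V_2'$, since a separating edge can only carry the color $0$ there. So an element of $\cK$ that is non-scalar on $V_{2p}$ is non-scalar on $V_p$. The kernel of $\rho_p$ does not depend on the chosen root of unity, because the choices are Galois conjugate.
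\end{remark}

\section{Local Analysis of the Johnson Kernel}
\label{sec:local}

\subsection{The adjoint representation}

To dispose of scalars, let $\Mod(\Sigma)$ act on $\End_{R_p}(\cS_p)$ by conjugation through $\rho_p$. A choice of basis gives a linear representation
\[\pi_p\colon\Mod(\Sigma)\to\GL_d(R_p),\qquad d=(\operatorname{rank}\cS_p)^2.\]
Only scalars commute with all endomorphisms, so $\ker\pi_p=\ker\rho_p$. Under the embedding of (Q1), $\pi_p$ preserves the Hilbert--Schmidt inner product and is therefore unitary.

Fix a prime of $R_p$ above $p$, and let $E$ be the completion of $\Q(\zeta_{4p})$ at that prime. Then $\val(h)=1/(p-1)$.

\begin{lemma}
\label{lem:congruence}
For every prime $p\geq 5$, we have $\pi_p(\cK')\subset U_d(E)$.
\end{lemma}
\begin{proof}
Powers of $\zeta_p$ are congruent to $1$ modulo $h$. So by (Q2), $\pi_p(\tau)\equiv 1\pmod{h}$ for each separating twist $\tau$. This congruence does not depend on the basis, and the matrices satisfying it form a group. Hence it holds on all of $\pi_p(\cK)$.

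For $a,b\in\pi_p(\cK)$, we have
\[ab-ba=(a-1)(b-1)-(b-1)(a-1)\equiv 0\pmod{h^2}.\]
Thus $\pi_p(\cK)$ is abelian modulo $h^2$, and every $c\in\pi_p(\cK')$ satisfies
\[\val(c-1)\geq\frac2{p-1}>\frac1{p-1}.\qedhere\]
\end{proof}

\subsection{Comparing the two places}

\begin{proposition}
\label{prop:dichotomy}
Let $p\geq 5$ be prime and let $L\leq\cK'$ be any subgroup. Then $\pi_p(L)$ is abelian or contains a non-abelian free group.
\end{proposition}
\begin{proof}
Suppose $\pi_p(L)$ contains no non-abelian free group. By the Tits alternative in characteristic zero \cite{Tits72}, it is virtually solvable. Lemma \ref{lem:congruence} and Corollary \ref{cor:unipotent} show that each $c\in\pi_p(L')$ satisfies
\[(c-1)^d=0.\]
This is an identity between matrices over $R_p$, so it persists under the complex embedding of (Q1). There $c$ is unitary, hence diagonalizable, and so $c=1$. Therefore $\pi_p(L)$ is abelian.
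\end{proof}

\subsection{Proof of Theorem \ref{thm:quantum}}

Let $H\leq\cI$ be non-abelian, and put $L=H''$. By (M3) we have $H'\leq\cK$, so $L\leq\cK'$. By (M2), $H$ is not solvable, so $L$ is not abelian. Choose $f_1,f_2\in L$ with $[f_1,f_2]\neq 1$.

By (Q3), $\pi_p([f_1,f_2])\neq 1$ for all large primes $p$. For such $p$ the group $\pi_p(L)$ is not abelian, and Proposition \ref{prop:dichotomy} shows that it contains a non-abelian free group. Since $\pi_p$ and $\rho_p$ have the same kernel, so does $\rho_p(H)$. \qed

\section{Nonsolvable Representations}
\label{sec:representations}

\subsection{If the surface is closed}

\begin{proposition}
\label{prop:closed}
Let $H\leq\Mod(\Sigma)$ be a subgroup that is not virtually solvable. Then for all large primes $p$, the image of $H$ under $\sigma\oplus\pi_p$ is not virtually solvable.
\end{proposition}
\begin{proof}
If $H\cap\cI$ is non-abelian, apply Theorem \ref{thm:quantum} to it. If $H\cap\cI$ is abelian, then $\sigma(H)$ cannot be virtually solvable. Indeed, a solvable subgroup of finite index in $\sigma(H)$ would pull back to a solvable subgroup of finite index in $H$.
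\end{proof}

\subsection{If the surface has punctures}

Let $\PMod(S)$ be the subgroup of $\Mod(S)$ that fixes each puncture.

\begin{proposition}
\label{prop:punctured}
Suppose $S$ has $n\geq 1$ punctures, and $H\leq\PMod(S)$ is not virtually solvable. Then $\PMod(S)$ has a finite-dimensional complex representation in which the image of $H$ is not virtually solvable.
\end{proposition}
\begin{proof}
Let $\overline{S}$ be the compact surface with $n$ boundary circles whose interior is $S$. Let $M$ be its mapping class group, with the boundary fixed pointwise. The boundary twists generate a central subgroup $Z\leq M$, and $M/Z=\PMod(S)$ \cite[\S3.6]{FM12}.

Glue a one-holed torus to each boundary circle of $\overline{S}$. Since $\chi(S)<0$, this gives a closed surface $\Sigma$ of genus at least $2$. The natural map $M\to\Mod(\Sigma)$ is injective \cite[Thm.~3.18]{FM12}. The preimage $\widetilde{H}\leq M$ of $H$ is not virtually solvable. By Proposition \ref{prop:closed}, we can choose $p$ so that its image under $\theta=\sigma\oplus\pi_p$ is not virtually solvable.

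Each boundary circle of $\overline{S}$ separates $\Sigma$. Hence $\sigma(Z)=1$, and by (Q2) the group $\pi_p(Z)$ is generated by finitely many commuting elements of finite order. So $\theta(Z)$ is a finite central subgroup of the complex Zariski closure $\mathbf{G}$ of $\theta(M)$.

The quotient $\mathbf{G}/\theta(Z)$ is again a linear algebraic group, and $\theta$ descends to a homomorphism $\PMod(S)\to\mathbf{G}/\theta(Z)$. The image of $H$ is $\theta(\widetilde{H})/\theta(Z)$. It is not virtually solvable, because a central extension of a virtually solvable group is virtually solvable.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Gamma_0=\PMod(S)$, which means $\Mod(S)$ if $S$ is closed. It has finite index in $\Mod^\pm(S)$. By (M1), the group $H\cap\Gamma_0$ is not virtually solvable. Proposition \ref{prop:closed} or \ref{prop:punctured} gives a representation $\psi_0$ of $\Gamma_0$ in which its image is not virtually solvable.

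Let $\psi$ be the representation of $\Mod^\pm(S)$ induced from $\psi_0$. The restriction of $\psi$ to $\Gamma_0$ contains $\psi_0$ as a direct summand, so $\psi(H)$ is not virtually solvable. By the Tits alternative, it contains a non-abelian free group. \qed

\begin{remark}
The mapping class group of a compact surface, with boundary fixed pointwise, embeds in that of a closed surface by the gluing above. So Theorem \ref{thm:main} holds for these groups too.
\end{remark}

\section{Finite Quotients}
\label{sec:finite}

In this section we put $\Gamma=\Mod^\pm(S)$.

\subsection{Solvable images}

\begin{proof}[Proof of Theorem \ref{thm:frattini}(a)]
Suppose $N$ is not virtually abelian, and apply Theorem \ref{thm:main} to get $\psi$. As $\Gamma$ is finitely generated, $\psi(\Gamma)\subset\GL_d(R)$ for a finitely generated subring $R\subset\C$. The maximal ideals $\mathfrak{m}$ of $R$ have finite residue fields, and their intersection is zero.

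By hypothesis, the image of $N$ in each $\GL_d(R/\mathfrak{m})$ is solvable. By Zassenhaus's theorem \cite[Ch.~3]{Wehrfritz73}, its derived length is at most a number $z$ that depends only on $d$. The $z$-th derived subgroup of $\psi(N)$ is then trivial modulo every $\mathfrak{m}$, hence trivial. But $\psi(N)$ contains a non-abelian free group, a contradiction.
\end{proof}

\subsection{Nilpotent images}

\begin{proof}[Proof of Theorem \ref{thm:frattini}(b)]
By part (a), $N$ has an abelian normal subgroup $A$ of some finite index $m$. Choose an odd prime $\ell$ that does not divide $m$. Let $\Gamma_\ell$ be the group in (M4), which is normal of finite index in $\Gamma$. Put $B=A\cap\Gamma_\ell$. We first show that $B$ is central in $N$.

Consider the normal subgroups $\Delta$ of $\Gamma$ such that $\Delta\leq\Gamma_\ell$ and $\Gamma_\ell/\Delta$ is a finite $\ell$-group. Their intersection is trivial. Indeed, a normal subgroup of $\ell$-power index in $\Gamma_\ell$ has finitely many $\Gamma$-conjugates, whose intersection is such a $\Delta$, and (M4) applies.

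Fix $x\in N$, $b\in B$ and such a $\Delta$, and denote images in $\Gamma/\Delta$ by bars. The group $\overline{N}$ is finite and nilpotent, and $\overline{b}$ has $\ell$-power order. Write $\overline{x}=uv$, where $u$ and $v$ are powers of $\overline{x}$, the order of $u$ is a power of $\ell$, and the order of $v$ is prime to $\ell$.
\begin{itemize}
\item The element $v$ commutes with $\overline{b}$, since elements of coprime orders commute in a finite nilpotent group.
\item Since $\ell\nmid m$, the element $u$ is a power of $u^m$, hence a power of $\overline{x}^{\,m}\in\overline{A}$. So $u$ commutes with $\overline{b}$, because $A$ is abelian.
\end{itemize}
Thus $[x,b]\in\Delta$ for every $\Delta$, and $[x,b]=1$.

The center of $N$ therefore has finite index. By Schur's theorem, $N'$ is finite. Choose $\Delta$ with $\Delta\cap N'=1$, and let $c\geq 1$ bound the nilpotency class of the image of $N$ in $\Gamma/\Delta$. The $(c+1)$-st term of the lower central series of $N$ lies in $\Delta\cap N'$, so it is trivial.
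\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{thm:frattini}]
Let $G\leq\Gamma$, and let $q$ be a homomorphism from $\Gamma$ to a finite group. A maximal subgroup of $q(G)$ pulls back to a maximal subgroup of finite index in $G$. Hence $q(\Phi_f(G))$ lies in the Frattini subgroup of the finite group $q(G)$, which is nilpotent. Now apply part (b) to $N=\Phi_f(G)$.
\end{proof}

\subsection{The Lubotzky alternative}

Theorem \ref{thm:main} also transfers the consequences of strong approximation from linear groups to mapping class groups.

\begin{corollary}
Let $H\leq\Mod^\pm(S)$ be finitely generated and not virtually abelian.
\begin{enumerate}[(a)]
\item There are a subgroup $H_1\leq H$ of finite index and a connected, simply connected, $\Q$-simple algebraic group $\mathbf{G}$ such that $H_1$ maps onto $\mathbf{G}(\F_\ell)$ for almost all primes $\ell$.
\item Let $w_k$ be the simple random walk on $H$ for a finite symmetric generating set containing $1$. The probability that $w_k$ is a proper power in $H$ decays exponentially in $k$.
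\end{enumerate}
\end{corollary}
\begin{proof}
Both statements hold for finitely generated subgroups of $\GL_d(\C)$ that are not virtually solvable, by \cite[Window~9]{LS03} and \cite{LM12} respectively. Apply them to $\psi(H)$. Subgroups of finite index and their quotients pull back to $H$, and a proper power in $H$ maps to a proper power in $\psi(H)$.
\end{proof}

\section{Generalizations}
\label{sec:generalization}

\subsection{Subgroups that miss the Torelli group}

If $H\cap\cI$ is abelian, Proposition \ref{prop:closed} uses $\sigma$ and says nothing about $\rho_p(H)$. The method stops here because it needs a subgroup that is close to the identity for all $p$ at once. We also do not show that homological representations suffice for closed surfaces.

\subsection{Automorphisms of free groups}

We do not prove an analogue for $\Out(F_n)$. Homological representations alone cannot give one, as the following example shows.

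For $n\geq 3$, consider the automorphisms that fix $x_1,\ldots,x_{n-1}$ and send $x_n$ to $x_nw$, where $w\in\langle x_1,\ldots,x_{n-1}\rangle$. They form a non-abelian free subgroup of $\Out(F_n)$. Take a finite regular cover of the rose. The automorphisms for which $w$ lifts to a loop form a subgroup of finite index, and they act on the edges of the cover by operators $1+\nu_w$. Here $\nu_w$ kills the edges above the first $n-1$ petals, and sends the other edges into the span of those. These operators commute, so the image is virtually abelian.

\begin{question}
\begin{enumerate}
\item Let $H\leq\Mod(\Sigma)$ be a subgroup that is not virtually abelian. Does $\rho_p(H)$ contain a non-abelian free group for all large primes $p$?
\item Let $H$ be a finitely generated subgroup of $\Out(F_n)$, or of the automorphism group of a complex algebraic variety. If all finite quotients of $H$ are solvable, must $H$ be virtually solvable?
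\end{enumerate}
\end{question}

\end{document}
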